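\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[A Fourier obstruction to weak type $(1,1)$ bounds]{A Fourier obstruction to uniform weak type $(1,1)$ bounds for maximal functions associated to convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weak type $(1,1)$ constant of the centered maximal operator of any symmetric convex body is at least a power of the number of uncorrelated directions in which the modulus of its Fourier transform fails, by a fixed amount, to be decreasing. It follows that the constants grow at least polynomially for all unconditional bodies that are $q$-convex with $q>2$, and for the $\ell_2$-sums of any finite dimensional normed space that is not Euclidean. In the corresponding infinite sums, Lebesgue's differentiation theorem fails for every nondegenerate Gaussian product measure.
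\end{abstract}

\maketitle

\section{Introduction}

For a symmetric convex body $K\subset\R^d$, let $M_K$ be the centered maximal operator over the dilates of $K$, and let $c(K)$ be the best constant in its weak type $(1,1)$ inequality. Stein and Str\"omberg \cite{StSt} obtained $c(K)=O(d\log d)$ in general and $O(d)$ for Euclidean balls, and raised the question of bounds independent of $d$. Behind this question lies the aim of differentiating integrals in infinitely many dimensions, as in the work of Ti\v ser \cite{Ti} on Gaussian measures.

For $p>1$ the shape of $K$ appears to be irrelevant: the recent preprints \cite{MNSW} and \cite{Wa} give uniform $L^p$ bounds for unconditional bodies and for all symmetric bodies, respectively. At $p=1$ both the measure and the shape matter. Aldaz \cite{A1} found exponential growth for Euclidean balls when Lebesgue measure is replaced by a finite radial measure with a bounded decreasing density. He later proved that the constants for cubes and Lebesgue measure are unbounded \cite{A2}. A rate was given by Aubrun \cite{Au} and raised to $d^{1/4}$ by Iakovlev and Str\"omberg \cite{IS}. For Euclidean balls, Spector and Stockdale \cite{SS} obtained $O(\sqrt d\log d)$, and a uniform bound is announced in \cite{LD}. To our knowledge, the examples in the literature with $c(K)\to\infty$ all come from cubes, and no general condition on $K$ is known to be necessary for a uniform bound.

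This paper gives such a condition. Suppose that $|\widehat{\mathbf 1_K}|/|K|$ increases by at least $\eta$ somewhere along each of $n$ rays, pairwise orthogonal with respect to the covariance of $K$. We show in Theorem \ref{main} that, for every $\varepsilon>0$,
$$
c(K)\ge c_{\eta,\varepsilon}\,n^{1/12-\varepsilon}.
$$
No product structure, and no symmetry other than $K=-K$, is assumed. Thus a uniform bound forces the Fourier transform to be almost positive and almost radially decreasing on a subspace of bounded codimension.

This is a severe restriction. It excludes every family of unconditional bodies that are $q$-convex for a fixed $q>2$. It also excludes the unit balls of $\ell_2^m(X)$, $m\to\infty$, for every finite dimensional normed space $X$ that is not Euclidean, however close to Euclidean it may be. Granting the bound announced in \cite{LD}, which none of our proofs uses, we get the following characterization: \emph{the weak type $(1,1)$ constants of $\ell_2^m(X)$ are bounded in $m$ if and only if $X$ is a Hilbert space.} Finally, for non-Euclidean $X$ we show that differentiation of $L^1$ functions fails on $\ell_2(X)$ for every nondegenerate Gaussian product measure. The same holds on $\ell_q$, $2<q<\infty$. The closest earlier result is \cite[Theorem C]{Wa}, where failure for a generic renorming of Hilbert space is deduced from the theorem on cubes.

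The test functions come from statistics. They are likelihood ratios of a planted partition model, tuned to stay at its detection threshold while the radius varies. At the threshold the averages have a moderate $L^2$ norm, but sums over long cycles tell nearby radii apart. The use of second moments and cycles in such models goes back to \cite{ALR}, \cite{MNS} and \cite{Ba}. Klartag's bound \cite{Kl} on the Poincar\'e constant takes the place of independence.

\section{Notation and results}

Throughout, $\mu$ is a probability measure on $\R^d$ with an even log-concave density, and $U$, $U'$ are independent random vectors with law $\mu$. Put
$$
A_rf(x):=\int f(x+ry)\,d\mu(y),\qquad M^\mu f:=\sup_{r>0}A_r|f|,
$$
and let $c(\mu)$ be the least constant such that $\lambda|\{M^\mu f>\lambda\}|\le c(\mu)\|f\|_1$ for all $f$ and all $\lambda>0$. Here the level set and the norm are measured with Lebesgue measure. Letting $r\to0$ shows that $c(\mu)\ge1$. If $\mu$ is uniform on $K$, then $c(\mu)=c(K)$.

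The \emph{rise} of a function $\varphi$ on $[0,\infty)$ is
$$
\sup_{0\le s\le t}\big(|\varphi(t)|-|\varphi(s)|\big).
$$
The rise of $\mu$ in the direction $\xi\ne0$ is the rise of $t\mapsto\widehat\mu(t\xi)$, where $\widehat\mu(\xi):=\E\cos\langle\xi,U\rangle$. It is at least $-\widehat\mu(\xi)$, because $\widehat\mu$ has to vanish before it becomes negative. We call $\xi$ and $\xi'$ \emph{uncorrelated} if $\E\langle\xi,U\rangle\langle\xi',U\rangle=0$.

We start with a simple criterion: $c(\mu)$ is large if a function has many averages that are nearly disjoint and not too large in $L^2$.

\begin{proposition}\label{criterion}
Let $(\tau_y)_{y\in\R^d}$ be a jointly measurable, measure preserving action on a probability space $(\Omega,P)$. Let $F\ge0$ be bounded, with $\int F\,dP=1$, and put $u_r(\omega):=\E F(\tau_{rU}\omega)$. If the radii $r_1,\dots,r_J$ satisfy
$$
\max_i\int u_{r_i}^2\,dP\le B,\qquad \sum_{i<j}\int\min(u_{r_i},u_{r_j})\,dP\le1,
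$$
then $c(\mu)\log(JB)\ge J-3$.
\end{proposition}

\noindent{\em Proof.} Let $u:=\max_iu_{r_i}$. We first use Calder\'on's transference argument \cite{Ca}. For $R,S>0$ put $f_\omega(x):=F(\tau_x\omega)\mathbf 1_{\{|x|\le R+S\}}$. If $|x|\le R$, then $M^\mu f_\omega(x)\ge u(\tau_x\omega)-\delta_S$, where $\delta_S:=\|F\|_\infty\,\mu\{y:|y|\max_ir_i>S\}$. Applying the weak type inequality to $f_\omega$ and integrating in $\omega$ gives
$$
\lambda P(u>\lambda+\delta_S)\le c(\mu)(1+S/R)^d.
$$
Let $R\to\infty$ and then $S\to\infty$, to get $\lambda P(u>\lambda)\le c(\mu)$.

Now $u\ge\sum_iu_{r_i}-\sum_{i<j}\min(u_{r_i},u_{r_j})$ and $\int u^2\le JB$. Hence
$$
J-1\le\int u\le1+\int_1^{JB}P(u>\lambda)\,d\lambda+\frac1{JB}\int u^2\le2+c(\mu)\log(JB).
$$
This is the claim. \qed

\begin{remark}\label{compact}
We shall need some standard facts about the even log-concave densities $p$ on $\R$ with variance one. For an absolute constant $C_0$, they satisfy $p(x)\le C_0e^{-|x|/C_0}$ everywhere and $p(x)\ge1/C_0$ for $|x|\le1/C_0$. They form a compact class under weak convergence, and weak convergence implies pointwise convergence on $(-1/C_0,1/C_0)$.

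Let $\mathcal L$ be the compact space of their characteristic functions. Each $\varphi\in\mathcal L$ is real analytic, and $|\varphi(t)|\le2C_0/|t|$ because $p$ is unimodal. Convergence in $\mathcal L$ therefore implies uniform convergence on $\R$, as well as locally uniform convergence of all derivatives. In particular, the rise is continuous on $\mathcal L$.
\end{remark}

The next lemma is the only place where a positive rise is used. It produces multipliers that vary with the radius, while a weighted sum of their squares stays constant to high order.

\begin{lemma}\label{tuning}
Let $\ell\ge1$ be an integer and let $\varphi\in\mathcal L$ have positive rise. There exist a neighborhood $\mathcal N$ of $\varphi$ in $\mathcal L$, an even integer $k\ge2$, and positive numbers $a_1,\dots,a_p,C$ with the following property. Given any $n$ and any $\varphi_1,\dots,\varphi_n\in\mathcal N$, put
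$$
\Psi_j(t):=\Big(\frac1n\sum_{i=1}^n\varphi_i(a_je^t)^2\Big)^k.
$$
Then there are $w_1,\dots,w_p\in[1/C,C]$ such that, for $|t|,|t'|\le1/C$,
\begin{equation}\label{flat}
\Big|\sum_{j=1}^pw_j\Psi_j(t)-1\Big|\le C|t|^{\ell+1},\qquad |\Psi_1(t)-\Psi_1(t')|\ge\frac{|t-t'|}{C}.
\end{equation}
\end{lemma}

\noindent{\em Proof.} Since $\varphi$ has positive rise and vanishes at infinity, $\varphi^2$ has a nonzero local maximum at some $t_0>0$. By analyticity,
$$
\psi(t):=\varphi(t_0e^t)^2/\varphi(t_0)^2=1-bt^{2\nu}+O(|t|^{2\nu+1})
$$
for some $b>0$ and some integer $\nu\ge1$. Thus, as $k\to\infty$, the functions $\psi(k^{-1/(2\nu)}z)^k$ converge to $H(z):=\exp(-bz^{2\nu})$ locally uniformly in $\mathbb C$, and so do their derivatives.

The origin is interior to the convex hull of the curve $(H'(z),\dots,H^{(\ell)}(z))$, $z\in\R$. Otherwise some nontrivial combination $\sum_{l=1}^\ell c_lH^{(l)}$ would be nonnegative on $\R$. Having integral zero, it would vanish identically, and taking Fourier transforms would give $c_l=0$ for all $l$. So the origin is interior to the convex hull of finitely many points of the curve, say those with parameters $z_1,\dots,z_p$. Fix a large even $k$ and set $a_j:=t_0\exp(k^{-1/(2\nu)}z_j)$. After a diagonal change of coordinates in $\R^\ell$, we find that the origin is interior to the convex hull of the vectors
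$$
\Big(\frac{d^l}{dt^l}\varphi(a_je^t)^{2k}\Big|_{t=0}\Big)_{l=1}^{\ell},\qquad 1\le j\le p.
$$
Also $\varphi(a_j)\ne0$ for all $j$. Relabel so that the first of these vectors has a nonzero first coordinate.

If $\mathcal N$ is small, the vectors $v_j:=(\Psi_j^{(l)}(0))_{l=1}^\ell$ are close to the preceding ones, uniformly in $n$ and in the $\varphi_i$. Their convex hull then contains a fixed ball about the origin. For a small fixed $\delta>0$, write $-\delta\sum_jv_j$ as a convex combination of the $v_j$. This gives $\sum_jw_jv_j=0$ with $w_j\in[\delta,1+\delta]$. Divide the weights by $\sum_jw_j\Psi_j(0)$, which is bounded above and below. The derivatives of the $\Psi_j$ up to order $\ell+1$ are uniformly bounded on $[-1,1]$, and $|\Psi_1'(0)|$ is bounded below. Taylor's formula now yields (\ref{flat}). \qed

\begin{theorem}\label{main}
For all $\eta,\varepsilon>0$ there is a constant $c_{\eta,\varepsilon}>0$ such that the following holds for every $d$ and every probability measure $\mu$ on $\R^d$ with an even log-concave density. If $\mu$ has rise at least $\eta$ in $n$ pairwise uncorrelated directions $\xi_1,\dots,\xi_n$, then
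$$
c(\mu)\ge c_{\eta,\varepsilon}\,n^{1/12-\varepsilon}.
$$
If, in addition, the variables $\langle\xi_i,U\rangle$ are independent, then
$$
c(\mu)\ge c_{\eta,\varepsilon}\,n^{1/6-\varepsilon}.
$$
\end{theorem}

\noindent{\em Proof.} Normalize the $\xi_i$ so that $V_i:=\langle\xi_i,U\rangle$ has variance one, and let $\varphi_i\in\mathcal L$ be the characteristic function of $V_i$. Fix an integer $\ell\ge2$. By Remark \ref{compact}, finitely many of the neighborhoods given by Lemma \ref{tuning} cover the members of $\mathcal L$ with rise at least $\eta$. After discarding all but a fixed proportion of the indices, we may assume that all the $\varphi_i$ lie in one of them. Let $k$, $a_j$, $w_j$ and $\Psi_j$ be as in the lemma. From now on, the positive constants $c,C$ depend only on $\eta$ and $\ell$. Since $c(\mu)\ge1$, we may take $n$ large.

Set $\Lambda:=c_1\sqrt{n/\log n}$ in the general case, and $\Lambda:=c_1n$ in the independent case. Put
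$$
Q:=\lceil C_1\log n\rceil,\qquad D:=\big\lfloor(\Lambda/(32Q))^{1/3}\big\rfloor,\qquad N:=32D^3,
$$
so that $NQ\le\Lambda$. The small constant $c_1$ is chosen in Step 1, and the large constant $C_1$ in Step 5. We multiply all the weights $w_j$ by $1-1/(2D)$, without changing their names.

\smallskip
\noindent{\em Step 1: the radii.} Write $[n]:=\{1,\dots,n\}$ and give $S:=[n]^k\times(\R/2\pi\mathbb Z)^p$ the uniform probability. For $z=(i_1,\dots,i_k,\theta_1,\dots,\theta_p)\in S$, $y\in\R^d$ and $r\in[1,2]$, define
\begin{align*}
h_y(z)&:=\sum_{j=1}^p\sqrt{2w_j}\,\cos\big(\theta_j+a_j\langle\xi_{i_1}+\dots+\xi_{i_k},y\rangle\big),\\
g_r(z)&:=\sum_{j=1}^p\sqrt{2w_j}\,\varphi_{i_1}(a_jr)\cdots\varphi_{i_k}(a_jr)\cos\theta_j.
\end{align*}
These functions have mean zero. Their inner products in $L^2(S)$ are
\begin{align*}
\langle h_y,h_{y'}\rangle&=\sum_jw_j\operatorname{Re}\Big(\frac1n\sum_ie^{\mathrm ia_j\langle\xi_i,y-y'\rangle}\Big)^k,\\
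\langle g_r,h_y\rangle&=\sum_jw_j\operatorname{Re}\Big(\frac1n\sum_i\varphi_i(a_jr)e^{\mathrm ia_j\langle\xi_i,y\rangle}\Big)^k,\\
\langle g_r,g_s\rangle&=\sum_jw_j\Big(\frac1n\sum_i\varphi_i(a_jr)\varphi_i(a_js)\Big)^k.
\end{align*}
In particular $\|g_r\|^2=\sum_jw_j\Psi_j(\log r)$, and $\langle g_r,g_s\rangle\ge0$ since $k$ is even. By (\ref{flat}),
\begin{equation}\label{norm}
1-\frac1D\le\|g_r\|^2\le1\qquad\text{for }0\le\log r\le cD^{-1/(\ell+1)}.
\end{equation}
For $r,s$ in this range, keeping only the component $j=1$ and using (\ref{flat}) again, we get
$$
\|g_r-g_s\|\ge\sqrt{w_1}\,\big|\Psi_1(\log r)^{1/2}-\Psi_1(\log s)^{1/2}\big|\ge c|\log r-\log s|.
$$
So the range contains a set $\mathcal R$ of $J$ radii, with
\begin{equation}\label{number}
cD^{1/2-1/(\ell+1)}\le J\le\sqrt D,
\end{equation}
such that $\|g_r-g_s\|^2\ge20/D$ for distinct $r,s\in\mathcal R$. For such $r,s$,
\begin{equation}\label{angle}
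0\le\langle g_r,g_s\rangle\le1-\frac{10}D.
\end{equation}

Next consider, for $r,s\in\mathcal R$, the random variables
$$
\Delta_r:=\langle h_{rU},h_{rU'}\rangle-\|g_r\|^2,\qquad \Delta_{r,s}:=\langle g_r,h_{sU}\rangle-\langle g_r,g_s\rangle.
$$
If $\Delta$ is any of them, then $|\Delta|\le C\sum_j|Z_j-\E Z_j|$, where the $Z_j$ are the averages over $i$ in the formulas above. We have $|Z_j|\le1$. Moreover, $Z_j$ is a $C/\sqrt n$-Lipschitz function of the vector $(\langle\xi_i,U\rangle,\langle\xi_i,U'\rangle)_{i\le n}\in\R^{2n}$, which is log-concave, centered, and has identity covariance.

By Klartag's theorem \cite{Kl}, such a vector satisfies the Poincar\'e inequality with constant $C\log n$. By the theorem of Gromov and Milman \cite{GM}, every $1$-Lipschitz function $G$ of it then satisfies $\E\exp(c|G-\E G|/\sqrt{\log n})\le2$. Since $\Delta^2\le C|\Delta|$, for $c_1$ small we obtain
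\begin{equation}\label{conc}
\E\exp(\Lambda\Delta^2)\le2.
\end{equation}
In the independent case each $Z_j$ is an average of $n$ independent bounded variables, and (\ref{conc}) with $\Lambda=c_1n$ follows from Hoeffding's inequality. In both cases $\Lambda/D^2\ge Q$, so
\begin{equation}\label{good}
\mathbb P(|\Delta_{r,s}|>1/D)\le2e^{-Q}.
\end{equation}

\smallskip
\noindent{\em Step 2: the test function.} Choose an integer $L\ge N$ so large that $\beta:=\sqrt{N/(2L)}$ satisfies $\beta\|h_0\|_\infty\le1$. Let $\Omega_0:=([N]^2\times S)^L$, with the uniform probability. We think of a point $(b_l,b_l',z_l)_{l\le L}$ of $\Omega_0$ as a list of $L$ edges on the vertex set $[N]$, each carrying a mark in $S$. With $\sigma$ uniform on $\{-1,1\}^N$, put
$$
F_0:=\E_\sigma\prod_{l=1}^L\big(1+\beta\sigma_{b_l}\sigma_{b_l'}h_0(z_l)\big).
$$
Finally, let $\Omega:=\Omega_0^Q$ and $F(\omega_1,\dots,\omega_Q):=F_0(\omega_1)\cdots F_0(\omega_Q)$. This is a bounded probability density.

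Let $\tau_y$ act on every mark by
$$
\theta_j\mapsto\theta_j+a_j\langle\xi_{i_1}+\dots+\xi_{i_k},y\rangle,\qquad 1\le j\le p,
$$
leaving all discrete coordinates fixed. This action preserves measure, and composing $F$ with $\tau_y$ replaces $h_0$ by $h_y$. Define $u_r$ as in Proposition \ref{criterion}. A point of $\Omega$ with density $u_s$ can be sampled as follows. First draw $U$. Then, independently for each of the $Q$ factors, draw $\sigma$ and then $L$ independent triples $(b,b',z)$ with density
\begin{equation}\label{triple}
1+\beta\sigma_b\sigma_{b'}h_{sU}(z).
\end{equation}

\smallskip
\noindent{\em Step 3: the $L^2$ bound.} Let $\sigma'$ be an independent copy of $\sigma$ and put $\zeta:=\langle\sigma,\sigma'\rangle/N$. Integrating one triple at a time,
$$
\int(F_0\circ\tau_y)(F_0\circ\tau_{y'})=\E_\zeta\big(1+\beta^2\zeta^2\langle h_y,h_{y'}\rangle\big)^L\le\E_\zeta\exp\Big(\frac N2\zeta^2\langle h_y,h_{y'}\rangle\Big).
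$$
The variable $\zeta$ takes $N+1$ values. By Chernoff's bound, the value $t$ has probability at most $e^{-NI(t)}$, where
$$
I(t)=\frac{1+t}2\log(1+t)+\frac{1-t}2\log(1-t)\ge\frac{t^2}2+\frac{t^4}{12}.
$$
Take $y=rU$ and $y'=rU'$, with $r\in\mathcal R$. Then $\langle h_y,h_{y'}\rangle\le1+\Delta_r$ by (\ref{norm}), and $\Delta_rt^2/2-t^4/12\le\Delta_r^2$ for all $t$. So the last expectation is at most $(N+1)\exp(N\Delta_r^2)$. Raising this to the power $Q$ and using (\ref{conc}), we conclude that
\begin{equation}\label{second}
\int u_r^2\le(N+1)^Q\,\E\exp(NQ\Delta_r^2)\le2(N+1)^Q.
\end{equation}

\smallskip
\noindent{\em Step 4: long cycles.} Fix $r\in\mathcal R$. For a two-element set $e\subset[N]$, define on $\Omega_0$
$$
Y_e:=\beta\sum_{l=1}^L\mathbf 1_{\{\{b_l,b_l'\}=e\}}\,g_r(z_l),\qquad\text{and put}\qquad T:=\sum_\Gamma\prod_{e\in\Gamma}Y_e.
$$
Here $\Gamma$ runs over the cycles of the complete graph on $[N]$ with length in $(D,2D]$, regarded as sets of edges. There are $(N)_m/(2m)$ cycles of length $m$, where $(N)_m:=N(N-1)\cdots(N-m+1)$.

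Let $s\in\mathcal R$, possibly equal to $r$. Fix $\sigma$, and fix a value of $U$ for which $|\Delta_{r,s}|\le1/D$. Write $\E_*$ for the expectation when the triples are independent with density (\ref{triple}), and put $\kappa:=\langle g_r,h_{sU}\rangle$. By (\ref{norm}) and (\ref{angle}),
\begin{equation}\label{kappa}
1-\frac2D\le\kappa\le1+\frac1D\quad\text{if }s=r,\qquad|\kappa|\le1-\frac9D\quad\text{if }s\ne r.
\end{equation}

Multiplying each $Y_{\{b,b'\}}$ by $\sigma_b\sigma_{b'}$ does not change a product around a cycle. Let $Y_{e,l}$ be the $l$-th summand of $Y_e$ after this multiplication. Since $2\beta^2/N^2=1/(NL)$,
$$
\E_*Y_{e,l}=\frac\kappa{NL},\qquad\E_*Y_{e,l}^2=\frac{\|g_r\|^2}{NL}\le\frac1{NL},\qquad Y_{e,l}Y_{e',l}=0\quad(e\ne e').
$$
For the second identity we used $\int_Sg_r^2h_y=0$, which follows by adding $\pi$ to every $\theta_j$. By the third, distinct edges use distinct indices $l$ in every nonzero term of the expansions below. Consequently
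$$
\E_*T=\sum_{D<m\le2D}\frac{(N)_m(L)_m}{N^mL^m}\,\frac{\kappa^m}{2m}.
$$
The first fraction lies between $1-m^2/N\ge1/2$ and $1$, and the sum of $1/(2m)$ over $D<m\le2D$ lies between $1/4$ and $1/2$. For large $D$, (\ref{kappa}) therefore gives, with $\gamma:=10^{-4}$,
\begin{equation}\label{means}
\E_*T\ge\frac{e^{-5}}8\ge8\gamma\quad\text{if }s=r,\qquad|\E_*T|\le\frac{e^{-9}}2\le\gamma\quad\text{if }s\ne r.
\end{equation}

Now expand $T^2$ as a sum over pairs $\Gamma,\Gamma'$. An edge that belongs to just one of the two cycles uses one index $l$, and contributes at most $|\kappa|/N$. A common edge uses either one index twice or two distinct indices, and contributes at most $1/N+\kappa^2/N^2$. Hence
$$
\E_*T^2\le\Big(1+\frac1D\Big)^{4D}\Big(1+\frac4N\Big)^{2D}\sum_{\Gamma,\Gamma'}N^{-|\Gamma\cup\Gamma'|}\le e^5\sum_\Gamma N^{-|\Gamma|}\sum_{\Gamma'}N^{-|\Gamma'\setminus\Gamma|}.
$$
We have $\sum_\Gamma N^{-|\Gamma|}\le1/2$. In the inner sum, $\Gamma'=\Gamma$ contributes $1$, and the cycles with no edge in $\Gamma$ contribute at most $1/2$.

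Any other $\Gamma'$ consists, for some $j\ge1$, of $j$ arcs of $\Gamma$ alternating with $j$ paths whose edges are not in $\Gamma$. Each oriented arc can be chosen in at most $2(2D)^2$ ways. Once the arcs are chosen, a connecting path with $m\le2D$ edges can be chosen in at most $N^{m-1}$ ways, and it carries the weight $N^{-m}$. The total for a given $j$ is thus at most $(16D^3/N)^j=2^{-j}$. So the inner sum is at most $5/2$, and
\begin{equation}\label{variance}
\E_*T^2\le\tfrac54e^5\le200.
\end{equation}

\smallskip
\noindent{\em Step 5: conclusion.} Let $\widetilde T$ be $T$ truncated to the interval $[-200/\gamma,200/\gamma]$. By (\ref{variance}), $|\E_*\widetilde T-\E_*T|\le\gamma$. Define
$$
E_r:=\Big\{\omega\in\Omega:\ \frac1Q\sum_{i=1}^Q\widetilde T(\omega_i)\ge4\gamma\Big\}.
$$
Sample $\omega$ with density $u_s$ as in Step 2, and condition on a value of $U$ with $|\Delta_{r,s}|\le1/D$. The variables $\widetilde T(\omega_i)$ are then independent and bounded by an absolute constant. By (\ref{means}), their mean is at least $7\gamma$ if $s=r$, and at most $2\gamma$ if $s\ne r$. Hoeffding's inequality and (\ref{good}) show that, for $s\ne r$,
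$$
\int\min(u_r,u_s)\le\int_{\Omega\setminus E_r}u_r+\int_{E_r}u_s\le2e^{-cQ}+4e^{-Q}\le\frac1n,
$$
provided $C_1$ is large enough. As $J^2\le D\le n$, Proposition \ref{criterion} applies with $B=2(N+1)^Q$, by (\ref{second}). Since $\log(JB)\le C\log^2n$, it follows from (\ref{number}) that
$$
c(\mu)\ge\frac c{\log^2n}\Big(\frac\Lambda{\log n}\Big)^{\frac16-\frac1{3(\ell+1)}}.
$$
Taking $\ell$ large in terms of $\varepsilon$ proves both assertions. \qed

\begin{corollary}\label{subspace}
For every $\eta>0$ there is a constant $C_\eta$ such that, for every symmetric convex body $K$ in any dimension, there exists a subspace of codimension at most $C_\eta\,c(K)^{13}$ in all of whose directions the uniform measure on $K$ has rise less than $\eta$. In particular, $\widehat{\mathbf 1_K}>-\eta|K|$ on that subspace.
\end{corollary}

\noindent{\em Proof.} Take a maximal family of pairwise uncorrelated directions with rise at least $\eta$. By Theorem \ref{main}, it has at most $C_\eta\,c(K)^{13}$ members. The vectors uncorrelated with all of them form the required subspace. \qed

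\medskip
We turn to two classes of bodies where the hypothesis can be checked. A norm on $\R^d$ is \emph{unconditional} if it is invariant under changes of sign of the coordinates. Such a norm is \emph{$q$-convex} (with constant one) if
$$
\big\|(|x|^q+|y|^q)^{1/q}\big\|^q\le\|x\|^q+\|y\|^q,
$$
the operations on the left being taken coordinatewise. Examples are $\big\||x|^q\big\|_*^{1/q}$, where $\|\cdot\|_*$ is an arbitrary unconditional norm.

\begin{corollary}\label{lattice}
Let $2<q<\infty$ and $\varepsilon>0$. If $K\subset\R^d$ is the unit ball of an unconditional $q$-convex norm, then $c(K)\ge c_{q,\varepsilon}\,d^{1/12-\varepsilon}$.
\end{corollary}

\noindent{\em Proof.} We may assume $d\ge2$. The coordinates are uncorrelated, and we rescale them to have variance one. Fix a coordinate, let $p$ be its density, and let $K_t$ be the part in the positive orthant of the section of $K$ where this coordinate equals $t$. Then $p(t)$ is proportional to $|K_t|$.

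Let $t>0$, $y\in K_0$, $z\in K_t$ and $0<\lambda<1$. By $q$-convexity, $K_{\lambda^{1/q}t}$ contains $((1-\lambda)y^q+\lambda z^q)^{1/q}$, and hence also the coordinatewise smaller vector $y^{1-\lambda}z^\lambda$. The Pr\'ekopa--Leindler inequality in logarithmic coordinates gives
$$
p(\lambda^{1/q}t)\ge p(0)^{1-\lambda}p(t)^\lambda.
$$
Taking $t=1/C_0$, with $C_0$ as in Remark \ref{compact}, we obtain
\begin{equation}\label{top}
0\le p(0)-p(x)\le C_q|x|^q\qquad\text{for }|x|<1/C_0.
\end{equation}

The members $\varphi$ of $\mathcal L$ whose densities satisfy (\ref{top}) form a compact set. Each of them takes a negative value. Indeed, if $\varphi\ge0$, then $\varphi$ is integrable because $p$ is bounded, and near the origin
$$
p(0)-p(x)=\frac1{2\pi}\int(1-\cos xt)\varphi(t)\,dt.
$$
Dividing by $x^2$ and using (\ref{top}) and Fatou's lemma gives $\int t^2\varphi(t)\,dt=0$, which is absurd. By continuity, the rise is at least some $\eta_q>0$ on this compact set. Now apply Theorem \ref{main} with $n=d$. \qed

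\medskip
For a finite dimensional normed space $X\ne\{0\}$, let $\ell_q^m(X)$ be $X^m$ with the norm $(\sum_i\|x_i\|^q)^{1/q}$, and let $\ell_q(X)$ be the corresponding space of sequences. We use the theorem of Bretagnolle, Dacunha-Castelle and Krivine \cite{BDK}, which builds on Schoenberg's work \cite{Sc}: for $1\le q\le2$, the function $\exp(-\|x\|^q)$ is positive definite if and only if $X$ embeds linearly and isometrically in $L_q$. For $q>2$ it is never positive definite, as restriction to a line shows.

\begin{corollary}\label{sums}
Suppose that $2<q<\infty$, or that $1\le q\le2$ and $X$ does not embed linearly and isometrically in $L_q$. Then, for every $\varepsilon>0$, the unit ball $K_m$ of $\ell_q^m(X)$ satisfies
$$
c(K_m)\ge c_{X,q,\varepsilon}\,m^{1/6-\varepsilon}.
$$
In particular, this holds for $q=2$ whenever $X$ is not Euclidean.
\end{corollary}

\noindent{\em Proof.} Let $\mu_1$ be the probability measure on $X$ with density proportional to $\exp(-\|x\|^q)$. This density is continuous, bounded and not positive definite, so $\widehat{\mu_1}(\xi)<0$ for some $\xi$. Placing $\xi$ in each of the $m$ factors gives $m$ directions with the same positive rise for $\mu_m:=\mu_1^{\otimes m}$, and the corresponding variables are independent. By Theorem \ref{main},
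\begin{equation}\label{product}
c(\mu_m)\ge c_{X,q,\varepsilon}\,m^{1/6-\varepsilon}.
\end{equation}
The density of $\mu_m$ is a decreasing function of the norm of $\ell_q^m(X)$. So $\mu_m$ is an average of uniform measures on dilates of $K_m$, and $M^{\mu_m}f\le M_{K_m}f$. \qed

\medskip
The next result carries this obstruction to infinite dimensions. It applies in particular to all Gaussian measures with independent nondegenerate coordinates, regardless of how fast their variances decay.

\begin{theorem}\label{infinite}
Let $X$ and $q$ be as in Corollary \ref{sums}. Let $\nu$ be a Borel probability measure on $\ell_q(X)$ under which the coordinates are independent and have continuous positive densities on $X$. Then there is a nonnegative $f\in L^1(\nu)$ such that, for $\nu$-almost every $x$,
$$
\limsup_{r\to0}\frac1{\nu(B(x,r))}\int_{B(x,r)}f\,d\nu=\infty.
$$
\end{theorem}

\noindent{\em Proof.} Fix $j\ge1$ and put $W:=2^jj(j+2)$. By (\ref{product}), $c(\mu_m)>W$ for some $m$. Let $A_r$ denote the averages with respect to $\mu_m$. By approximation, there are a continuous compactly supported $g\ge0$ on $X^m$ and a finite set $\mathcal R$ of radii such that the bounded set $E:=\{\max_{r\in\mathcal R}A_rg>1\}$ satisfies $|E|>W\int g$.

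Periodize $g$, using as fundamental domain a cube that contains $E$, and let $\delta$ be the proportion of the cube occupied by $E$. The periodized function has mean less than $\delta/W$. As in \cite{St}, add $\lceil(j+1)/\delta\rceil$ independent random translates of it. The expected proportion of the cube not covered by the corresponding translates of $E$ is at most $e^{-j-1}$. Choosing suitable translates and multiplying the sum by $j$, we obtain a continuous periodic $G\ge0$ with mean less than $2^{-j}$, such that $\max_{r\in\mathcal R}A_rG>j$ outside a periodic set of density less than $2^{-j}$.

Let $\pi$ be the projection onto the first $m$ coordinates. For $t>0$, let $\nu_{x,t}$ be the probability measure proportional to $\exp(-\|y-x\|^q/t^q)\,d\nu(y)$. It is again a product measure. Since the coordinate densities of $\nu$ are continuous and positive, the law of $\pi(y-x)/t$ under $\nu_{x,t}$ tends to $\mu_m$ in total variation as $t\to0$, for every $x$. Hence, for every $x$ and every $r\in\mathcal R$,
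$$
\int G(\pi y/t)\,d\nu_{x,rt}(y)-A_rG(\pi x/t)\longrightarrow0\qquad(t\to0).
$$
Also, $\pi x$ has a density under $\nu$, so the integral of any bounded measurable periodic function of $\pi x/t$ tends to its mean. Therefore, for $t$ small enough, $f_j(y):=G(\pi y/t)$ satisfies
$$
\int f_j\,d\nu<2^{-j},\qquad\nu\Big\{x:\max_{r\in\mathcal R}\int f_j\,d\nu_{x,rt}\le j-1\Big\}<2^{1-j}.
$$

Set $f:=\sum_jf_j\in L^1(\nu)$. By the Borel--Cantelli lemma, $\sup_t\int f\,d\nu_{x,t}=\infty$ for almost every $x$. Almost every $x$ is in the support of $\nu$, and for such $x$ each $\nu_{x,t}$ is an average of normalized restrictions of $\nu$ to balls centered at $x$. So the ball averages of $f$ at $x$ are unbounded. Those with radius at least $r_0$ do not exceed $\|f\|_{L^1(\nu)}/\nu(B(x,r_0))$, and the theorem follows. \qed

\begin{remark}
Corollary \ref{sums} and Theorem \ref{infinite} apply to $q=2$ and $X=\ell_p^2$ for every $p\ne2$. The spaces $\ell_2^m(\ell_p^2)$ are within Banach--Mazur distance $2^{|1/2-1/p|}$ of Euclidean space. For $1<p<\infty$ they are also uniformly convex and uniformly smooth, with moduli independent of $m$. So neither these properties nor closeness to the Euclidean ball implies a uniform weak type $(1,1)$ bound.
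\end{remark}

\begin{remark}
We do not claim that the exponents are optimal, or that the necessary condition in Corollary \ref{subspace} is sufficient. The gap between $1/12$ and $1/6$ comes only from the value of $\Lambda$ available in (\ref{conc}). For cubes, the bound $d^{1/4}$ of \cite{IS} is better than ours. Corollary \ref{sums} gives no information on the $\ell_q$ balls with $1\le q<2$, since $\R$ embeds in $L_q$.
\end{remark}

\end{document}
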